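\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Yamabe invariant of the direct product of a sphere and a surface of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

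\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma_k$ be the closed orientable surface of genus $k\ge1$. We prove that the Yamabe constant of every conformal class on $S^2\times\Sigma_k$ is at most $8\sqrt6\,\pi-ck^{-2/3}$, where $8\sqrt6\,\pi$ is the Yamabe invariant of $S^4$ and $c>0$ is universal. We also show that the exponent $2/3$ is optimal: for infinitely many $k$, a direct product metric has Yamabe constant at least $8\sqrt6\,\pi-Ck^{-2/3}$. Moreover, the Yamabe invariants of $S^2\times\Sigma_k$ converge to that of $S^4$, and so they take infinitely many values. For the upper bound we use instantons to construct an action of $\pi_1(\Sigma_k)$, with small Poincar\'e series, on an almost hyperbolic $5$-manifold.
\end{abstract}

\tableofcontents

\section{Introduction}
The \textit{Yamabe invariant} goes back to Kobayashi \cite{Ko} and Schoen \cite{Sc}. For a closed $4$-manifold $M$, it is defined by
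\begin{align*}
\mu(M,[g])=\inf_{\tilde g\in[g]}\frac{\int_MR^{\tilde g}d\mu^{\tilde g}}{\Vol(M,\tilde g)^{1/2}},
&&\sigma(M)=\sup_{[g]}\mu(M,[g]),
\end{align*}
where $R^{\tilde g}$ is the scalar curvature. Aubin \cite{Au} proved that $\sigma(M)\le\sigma(S^4)=8\sqrt6\,\pi$. For a direct product metric $g=g_1\oplus g_2$, Otoba--Roos \cite{OR} introduced two intermediate invariants. They take the supremum over the \textit{multiconformal class} $[\![g]\!]=\{f_1^2g_1\oplus f_2^2g_2\}$, or over all metrics that make the factors orthogonal, and obtain
\begin{equation}\label{eq:chain}
\mu(M,[g])\le\sigma(M,[\![g]\!])\le\sigma_\perp(M)\le\sigma(M)\le\sigma(S^4).
\end{equation}
Their main theorem decides when $\sigma(M,[\![g]\!])$ is positive. One would then like to know how large these invariants are, and how much is lost by using only metrics adapted to the product. We study these questions for $S^2\times\Sigma_k$, where $\Sigma_k$ is the closed orientable surface of genus $k$.

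The letters $c$ and $C$ will stand for positive universal constants, which may change from line to line. The Laplacian $\Delta$ is a nonpositive operator, $\Hyp^n$ is hyperbolic space, and $\mathbb H$ denotes the quaternions.

We first review upper bounds. The Yamabe invariant of a compact complex surface is known whenever its Kodaira dimension is not $-\infty$; see LeBrun \cite{L2,L3}. Much less is known when $\sigma>0$. LeBrun \cite{L1} proved $\sigma(\mathbb{CP}^2)=12\sqrt2\,\pi$, and Gursky--LeBrun \cite{GL} improved Aubin's bound for connected sums of one, two or three copies of $\mathbb{CP}^2$ with copies of $S^1\times S^3$. These bounds use a definite intersection form. We know of no published improvement of Aubin's bound for $\sigma(S^2\times\Sigma_k)$.

We next review lower bounds. Connected sums of copies of $S^1\times S^3$ have $\sigma=\sigma(S^4)=61.56\ldots$ by \cite{Ko,Sc}. By enlarging the second factor of a product, Akutagawa--Florit--Petean \cite{AFP} proved that $\sigma(S^2\times\Sigma_k)$ is at least the Yamabe constant of $S^2\times\R^2$. According to their numerical computation, this constant is less than $59.41$.

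Our main result applies to all metrics, whether or not they respect the product structure.

\begin{theorem}\label{thm:main}
Let $M$ be $S^2\times\Sigma_k$ or the nontrivial orientable $S^2$-bundle over $\Sigma_k$, where $k\ge1$. Then
\[
\sigma(M)\le\sigma(S^4)-ck^{-2/3}.
\]
\end{theorem}

The exponent cannot be improved, even for direct product metrics.

\begin{theorem}\label{thm:lower}
For infinitely many $k$, there is a direct product metric $g$ on $S^2\times\Sigma_k$ with
\[
\mu(S^2\times\Sigma_k,[g])\ge\sigma(S^4)-Ck^{-2/3}.
\]
For every $k\ge2$, there is one with $\mu(S^2\times\Sigma_k,[g])\ge\sigma(S^4)-Ck^{-c}$.
\end{theorem}

Thus, along a sequence of genera, each of the first four terms of \eqref{eq:chain} falls short of $\sigma(S^4)$ by an amount comparable to $k^{-2/3}$. The invariants $\sigma(S^2\times\Sigma_k)$ converge to $\sigma(S^4)$ without reaching it, so that ruled surfaces have infinitely many different Yamabe invariants.

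We deduce Theorem \ref{thm:main} from the following statement. The powers of $\e$ in it are what produce the exponent $2/3$.

\begin{theorem}\label{thm:action}
Let $M$ be as in Theorem \ref{thm:main}, and assume $\mu(M,[g])\ge(1-\e^2)\sigma(S^4)$ with $0<\e\le c$. Then $\pi_1(M)$ acts isometrically on a complete simply connected $5$-manifold $\widetilde X$ with sectional curvatures in $[-1-C\e,-1+C\e]$, and
\begin{equation}\label{eq:poincare}
\sum_{\gamma\in\pi_1(M)\setminus\{1\}}e^{-(1+C\e)d(x,\gamma x)}\le C\e^2
\qquad\text{for all }x\in\widetilde X.
\end{equation}
\end{theorem}

For conformally flat manifolds, the relation between the conformal Laplacian and Poincar\'e series is due to Schoen--Yau \cite{SY}; see also Nayatani \cite{Na}. Here we have neither a developing map nor a curvature bound. We build $\widetilde X$ from almost minimizers of the Yamabe quotient, and these are supplied by instantons. The use of harmonic spinors as test functions follows Hijazi \cite{Hi} and Gursky--LeBrun \cite{GL}, and a different link between instantons and Yamabe constants appears in \cite{GKS}. The picture of an instanton moduli space as an asymptotically hyperbolic filling comes from Donaldson's collar theorem and from Groisser--Murray \cite{GM}.

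\begin{remark}
We do not determine the exact value of $\sigma(S^2\times\Sigma_k)$ or the coefficient of $k^{-2/3}$, and we prove the matching lower bound only for the genera of certain arithmetic surfaces. The proof of Theorem \ref{thm:main} needs irreducible flat connections, so it does not apply to $S^2\times S^2$.
\end{remark}

Sect.~\ref{sect:prelim} collects elementary properties of almost minimizers. In Sect.~\ref{sect:instanton}, we show that an instanton determines a metric which resembles the unit sphere. The $5$-manifold is constructed in Sect.~\ref{sect:bubbles}, a Harnack inequality on it is proved in Sect.~\ref{sect:harnack}, and a complete component is found in Sect.~\ref{sect:complete}. Theorems \ref{thm:action} and \ref{thm:main} are proved in Sect.~\ref{sect:upper}, and Theorem \ref{thm:lower} in Sect.~\ref{sect:lower}.

\section{Almost minimizers of the Yamabe quotient}\label{sect:prelim}
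In Sects.~\ref{sect:prelim}--\ref{sect:complete}, $(M,g)$ is a closed connected $4$-manifold with $\mu(M,[g])\ge(1-\e^2)\sigma(S^4)$, and $\e>0$ is smaller than a universal constant. Integrals and $L^p$ norms on $4$-manifolds refer to the measure $d\mu^g/\Vol(S^4(1))$.

Let $L=-\Delta+R/6$, and let $H$ be the space $W^{1,2}(M)$ with the Hilbert norm $\|u\|^2=\int uLu$. Our assumption reads
\begin{equation}\label{eq:sobolev}
J(u):=\|u\|^2-2(1-\e^2)\|u\|_4^2\ge0.
\end{equation}
Hence $L^{-1}:L^{4/3}\to H$ is universally bounded, and
\[
N(u)=u-2L^{-1}(u^3),\qquad K_uh=L^{-1}(u^2h)
\]
are polynomials in $u\in H$ with universally bounded coefficients. The operator $K_u$ is compact, self-adjoint and nonnegative on $H$. All of this is conformally invariant, provided we replace $u$ by $u/v$ when passing from $g$ to $v^2g$.

We write $O_p(\e)$, $O_H(\e)$, $O_{H^*}(\e)$ for terms of norm at most $C\e$ in $L^p$, $H$, $H^*$, respectively. The constants in the conclusion of a lemma may depend on those in its hypotheses. They never depend on $(M,g)$ or $\e$, and $o(1)$ has the same uniformity as $\e\to0$.

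\begin{definition}
A function $u\in H$ is \textit{almost minimal} if $\|u\|_4=1$ and $\|u\|^2\le2+O(\e^2)$. A metric in $[g]$ is \textit{balanced} if, with respect to it, the function $1$ is almost minimal and $R=12+O_2(\e)$.
\end{definition}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $u$ is almost minimal, then $N(u)=O_H(\e)$, and every $v=u+O_H(\e)$ with $\|v\|_4=1$ is almost minimal.
\item Let $u,v\ge0$ have unit $L^4$ norm. If $N(u),N(v)=O_H(\e)$ and $u^2-v^2=O_2(\e)$, then $u-v=O_H(\e)$.
\item If $\|u\|_4=1+O(\e)$, $N(u)=O_H(\e)$, $h=O_H(1)$ and $\int u^3h=0$, then $\|h\|^2\ge6\int u^2h^2-o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $J$ is nonnegative and has bounded Hessian near $u$, and its gradient at $u$ is $2N(u)+O_H(\e^2)$. This gives (1). For (2), use $u-v=N(u)-N(v)+2L^{-1}(u^3-v^3)$ and $|u^3-v^3|\le|u^2-v^2|(u+v)$. For (3), take $s=\e^{1/3}$ in
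\[
0\le J(u+sh)=s^2\Big(\|h\|^2-6\int u^2h^2\Big)+O(\e+s^3).\qedhere
\]
\end{proof}

For a balanced metric, $\|u\|^2$ is universally equivalent to $\|du\|_2^2+\|u\|_2^2$. Lemma \ref{lem:basic} (3) with $u=1$ gives the Poincar\'e inequality
\begin{equation}\label{eq:gap}
\|df\|_2^2\ge3\|f-\bar f\|_2^2,\qquad\bar f=\int f.
\end{equation}
For sections of a bundle with a metric connection, $O_H$ and $O_{H^*}$ will refer to the $W^{1,2}$ norm of a balanced metric and to its dual. The embedding $W^{1,2}\subset L^4$ remains universally bounded by Kato's inequality.

\begin{lemma}\label{lem:smooth}
Let $g$ be balanced, and let $\mathcal L=\nabla^*\nabla+W$, where $W=O_\infty(1)$ is a smooth symmetric endomorphism. Assume $s=O_2(1)$ and $\mathcal Ls=O_{H^*}(\delta)$. Then the spectral projection $s'$ of $s$ to the interval $[-1,1]$ satisfies $s'=O_\infty(1)$ and $s-s'=O_H(\delta)$.
\end{lemma}
\begin{proof}
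The Sobolev and Kato inequalities bound $e^{-\mathcal L}:L^2\to L^\infty$ by Moser iteration, and $s'=e^{-\mathcal L}(e^{\mathcal L}s')$. On the complementary spectral subspace, $|\mathcal L|\ge c(\mathcal L+C)$.
\end{proof}

\section{Instantons and approximate Killing spinors}\label{sect:instanton}
From now until the end of Sect.~\ref{sect:complete}, $M$ is spin and has signature zero. Its spinor bundle $S=S^+\oplus S^-$ is a sum of two quaternionic line bundles.

\begin{definition}
An \textit{almost instanton} is a unitary connection $A$ on a complex rank $2$ bundle $E$ with $c_1^2=0$ and $c_2=1$, such that $\|F_A^+\|_2+\|\tr F_A\|_2\le\e^2$.
\end{definition}

The twisted Dirac operator $D_A$ has complex index $1$ on $S^-\otimes E$, and complex index $4$ on $S^-\otimes_\R\su(E)$. Identify $S^-\otimes E$ with $\Hom(S^-,E)$, and let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices in a unitary frame of $S^-$. The Lichnerowicz formula takes the form
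\begin{equation}\label{eq:lich}
D_A^2\psi=\nabla^*\nabla\psi+\frac R4\psi-\sum_aT_a\psi\tau_a+O_2(\e^2)\psi.
\end{equation}
Here the $T_a$ are trace-free Hermitian endomorphisms of $E$ that represent the trace-free part of $F_A^-$. We put $|T|^2=\frac12\sum\tr T_a^2$. The standard instanton on the unit sphere is $E=S^-$. Its identity map is parallel, so $T_a=\tau_a$ there. This fixes the constant in the Chern--Weil formula, and for every almost instanton we obtain
\[
\int|T|^2=3+O(\e^4).
\]
Define a smooth function $w_A>0$ by $w_A^4=|T|^2/3+\e^4/\!\int1$. Let $v_A>0$ be the first eigenfunction of $Lv=\lambda w_A^2v$, normalized by $\|v_A\|_4=1$. It depends continuously on the gauge class of the induced connection on $\su(E)$.

\begin{definition}
A metric $v^2g$ is \textit{almost round} if it is balanced and $v=v_A+O_H(\e)$ for some almost instanton $A$.
\end{definition}

\begin{lemma}\label{lem:zero}
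\begin{enumerate}
\item We have $v_A^2-w_A^2=O_2(\e)$, and $v_A^2g$ is almost round.
\item In an almost round metric, there is a smooth map $B:\su(E)\to\su(S^-)$ which is pointwise a multiple, by a factor $\beta\in[0,1]$, of a Lie algebra isomorphism, and
\[
1-\beta=O_2(\e),\qquad\nabla B=O_2(\e),\qquad iT_a=B^*(i\tau_a)+O_2(\e).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\psi\in\Gamma(S^-\otimes E)$ with $D_A\psi=0$ such that $u=|\psi|^{2/3}$ has unit $L^4$ norm. Where $\psi\ne0$, let $m_a$ be the trace-free part of $2\psi\tau_a\psi^*/|\psi|^2$. The singular value decomposition of $\psi$ shows that
\[
|m|^2=1+2\rho^2,\qquad\rho:=2|\det\psi|/|\psi|^2\le1.
\]
The refined Kato inequality $|d|\psi||^2\le\frac34|\nabla\psi|^2$ says that $Z:=|\nabla\psi|^2-3u|du|^2\ge0$. We integrate $u\Delta u$ using \eqref{eq:lich} and obtain
\begin{equation}\label{eq:kato}
\|u\|^2+\frac23\int_{\psi\ne0}\frac Zu\le\frac23\int\langle T,m\rangle u^2+C\e^2.
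\end{equation}
To deal with the zeros of $\psi$, one first does this for $(|\psi|^2+s)^{1/3}$ and lets $s\to0$ by Fatou's lemma. By conformal covariance of $D_A$, \eqref{eq:kato} holds in every metric of $[g]$.

The right side of \eqref{eq:kato} is at most $2+C\e^2$, whereas $\|u\|^2\ge2-2\e^2$. Hence $u$ is almost minimal, and
\begin{equation}\label{eq:defects}
\int_{\psi\ne0}\frac Zu+\|T-u^2m\|_2^2+\int u^4(1-\rho)\le C\e^2.
\end{equation}
Since $\langle T,m\rangle\le3w_A^2$, we also have $\int w_A^2u^2\ge1-C\e^2$. The first eigenvalue therefore satisfies $\lambda\le2+C\e^2$. Now
\[
2-2\e^2\le\|v_A\|^2=\lambda\int w_A^2v_A^2\le\lambda(1+C\e^4).
\]
Thus $v_A$ is almost minimal, $\lambda=2+O(\e^2)$, and both $u^2$ and $v_A^2$ equal $w_A^2+O_2(\e)$. The $L^2$ norm of $R-12$ for the metric $v_A^2g$ is $6\|\lambda w_A^2-2v_A^2\|_2$. This proves (1).

By Lemma \ref{lem:basic}, $u=v_A+O_H(\e)$. In an almost round metric we thus have $u=1+O_H(\e)$, and \eqref{eq:defects} gives $\int_{\psi\ne0}|\nabla\psi|^2/u\le C\e^2$. Let $\beta$ be a fixed cutoff function of $(u,\rho)$ which equals $1$ near $(1,1)$ and is supported in $\{|u-1|\le\frac12,\ \rho\ge\frac12\}$. Put $B=\beta\Ad_\Theta^{-1}$, where $\Theta$ is the unitary factor in the polar decomposition of $\psi$. Then $B$ is a smooth, compactly supported, equivariant function of $\psi$, so $\nabla B=O_2(\e)$. The other two estimates follow from \eqref{eq:defects} and $|m_a-\Theta\tau_a\Theta^*|\le C(1-\rho)$.
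\end{proof}

We now produce substitutes for the five coordinate functions of $S^4\subset\R^5$.

\begin{proposition}\label{prop:coordinates}
In an almost round metric, there are smooth functions $\Phi_1,\dots,\Phi_5$ and vector fields $V_1,\dots,V_5$, all $O_\infty(1)$, such that
\begin{align}\label{eq:coordinates}\begin{split}
&\grad\Phi_i=V_i+O_2(\e),\qquad\nabla V_i=-\Phi_i\,\mathrm{Id}+O_2(\e),\\
&\Phi_i\Phi_j+\langle V_i,V_j\rangle=\delta_{ij}+O_2(\e),\qquad\textstyle\sum_i\Phi_i^2=1+O_2(\e).
\end{split}\end{align}
\end{proposition}
\begin{proof}
Let $D$ be the untwisted Dirac operator, and let $P_Y\eta=\nabla_Y\eta+\frac14Y\cdot D\eta$ be the twistor operator. Then
\begin{equation}\label{eq:twistor}
D^2=\nabla^*\nabla+\frac R4,\qquad P^*P=\frac34(D^2-4)-\frac14(R-12).
\end{equation}
In particular, $D^{-1}$ is universally bounded from $H^*$ to $L^2$ and from $L^2$ to $H$.

Let $\iota_0:S^-\to S^-\otimes\su(S^-)$ be the parallel isometric inclusion of the summand of spin $\frac12$. Under $T^*M\otimes S^-\cong S^+\oplus(S^+\otimes\su(S^-))$, the section $D(\iota_0\eta)$ is a nonzero constant multiple of $P\eta$, by Schur's lemma. For the standard instanton and a representation of spin $j$, the curvature term in the Lichnerowicz formula equals $2\big(j'(j'+1)-j(j+1)-\frac34\big)$ on the summand of total spin $j'$. For $j=1$ it is therefore $2-6\iota_0\iota_0^*$. Put $\iota=B^*\iota_0$, so that $\iota^*\iota=\beta^2$. By Lemma \ref{lem:zero}, on $S^-\otimes\su(E)$ we have
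\[
D_A^2=\mathcal L+O_2(\e),\qquad\mathcal L:=\nabla^*\nabla+5-6\iota\iota^*,
\]
where the error is an endomorphism.

The kernel of $D_A$ on this bundle contains two sections which are $L^2$-orthonormal over $\mathbb H$. They are $O_H(1)$. Lemma \ref{lem:smooth} replaces them by sections $\chi_1,\chi_2$, orthonormal up to $O(\e)$, with
\begin{equation}\label{eq:chi}
\chi=O_\infty(1),\qquad D_A\chi=O_2(\e),\qquad\mathcal L\chi=O_{H^*}(\e).
\end{equation}

\textit{Step 1: the component of spin $\frac32$ is small.}
For $\chi=\chi_1$ or $\chi_2$, set
\[
\eta=\iota^*\chi,\qquad Q=1-\iota\iota^*,\qquad\xi=Q\chi,\qquad\delta=\e+\|\xi\|_{W^{1,2}}.
\]
Both $\eta$ and $\xi$ are $O_\infty(1)$. Since $B\iota=\beta^2\iota_0$, we have $\iota_0\eta=B\chi-(1-\iota_0\iota_0^*)B\xi$. Applying $D$ gives $P\eta=O_2(\delta)$, and hence $(D^2-4)\eta=O_{H^*}(\delta)$. For $\zeta=2D^{-1}\eta\in\Gamma(S^+)$, it follows that
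\begin{equation}\label{eq:zeta}
D\zeta=2\eta,\qquad D\eta-2\zeta=O_2(\delta),\qquad(\nabla^*\nabla-1)\zeta=O_{H^*}(\delta).
\end{equation}
By Lemma \ref{lem:smooth}, $\zeta=\zeta'+O_H(\delta)$ with $\zeta'=O_\infty(1)$. Thus $\nabla\eta$, and with it $\nabla\chi=\nabla\xi+\nabla(\iota\eta)$, is of the form $O_\infty(1)+O_2(\delta)$.

We test the last equation of \eqref{eq:chi} with $Q\xi=O_H(\delta)$. As $Q\nabla\chi=\nabla\xi+O_2(\e)$ and $Q\iota=(1-\beta^2)\iota$, we get
\[
\|\nabla\xi\|_2^2+5\|\xi\|_2^2\le C\e\delta+\int|\nabla\chi||\nabla Q||\xi|
\le C\e\delta+C\e\big(\|\xi\|_2+\delta\|\xi\|_\infty\big)\le C\e\delta.
\]
Therefore $\delta=O(\e)$. In particular, $\eta_1,\eta_2$ are $L^2$-orthonormal up to $O(\e)$, and so are $\zeta_1,\zeta_2$ by \eqref{eq:zeta}.

\textit{Step 2: approximate Killing spinors.}
Let $\Psi$ be the section of $\Hom_{\mathbb H}(\mathbb H^2,S)$ with columns $(\eta_j+\zeta_j')/\sqrt2$. It is $O_\infty(1)$. Consider the metric connection $\nabla'_Y=\nabla_Y+\frac12Y\cdot{}$ and put $\kappa=\e+\|\nabla'\Psi\|_2$. By \eqref{eq:gap}, $\Psi^*\Psi=1+O_2(\kappa)$. Since $\Psi$ is a square matrix, also $\Psi\Psi^*=1+O_2(\kappa)$. Hence
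\[
\sum_j(|\zeta_j|^2-|\eta_j|^2)=O_2(\kappa).
\]
On the other hand, \eqref{eq:twistor} and $D\zeta=2\eta$ give the identity
\[
\|P\zeta\|_2^2=\|P\eta\|_2^2-\frac34\|D\eta-2\zeta\|_2^2-\frac14\int(R-12)(|\zeta|^2-|\eta|^2).
\]
Sum this over $j$, and use $|\nabla'\phi|^2=|P\phi|^2+\frac14|(D-2)\phi|^2$. The result is $\kappa^2\le C\e\kappa$. Thus $\nabla'\Psi=O_2(\e)$ and $\Psi^*\Psi=1+O_2(\e)$.

\textit{Step 3: bilinear expressions.}
Equip Hermitian quaternionic endomorphisms with the inner product $\frac12\operatorname{Re}\tr$. Let $\Lambda_1,\dots,\Lambda_5$ be an orthonormal basis of the trace-free ones on $\mathbb H^2$. Let $\omega=\pm1$ on $S^\pm$. If $(e_a)$ is an orthonormal frame of $TM$, then $\omega,e_1\omega,\dots,e_4\omega$ is such a basis for $S$. Define
\[
\Phi_i=\langle\Psi\Lambda_i\Psi^*,\omega\rangle,\qquad\langle V_i,Y\rangle=\langle\Psi\Lambda_i\Psi^*,Y\omega\rangle.
\]
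Differentiation gives the first line of \eqref{eq:coordinates}. The $5\times5$ matrix with rows $(\Phi_i,V_i)$ is orthogonal wherever $\Psi$ is unitary, which gives the second line.
\end{proof}

\section{The manifold of bubbles}\label{sect:bubbles}
Until Proposition \ref{prop:chart}, we work in an almost round metric. Fix a smooth function $0\le\vartheta\le1$ which is supported in $(\frac12,2)$ and equals $1$ near $1$. For $f\in C^\infty(S^4)$, put
\[
\hat f=\vartheta(|\Phi|)\,f(\Phi/|\Phi|),\qquad\Phi=(\Phi_1,\dots,\Phi_5).
\]

\begin{lemma}\label{lem:transplant}
With constants that depend on finitely many derivatives of $f$ and $h$,
\[
\hat f\hat h=\widehat{fh}+O_2(\e),\qquad\Delta\hat f=\widehat{\Delta f}+O_{H^*}(\e),\qquad\int_M\hat f=\int_{S^4}f+O(\e).
\]
Moreover, $\hat1=1+O_H(\e)$, and the coordinate functions $y_i$ satisfy $\hat y_i=\Phi_i+O_2(\e)$.
\end{lemma}
\begin{proof}
If $F\in C^\infty(\R^5)$ vanishes on $S^4$, then $F(\Phi)=O_2(\e)$. This gives the $O_2$ statements. For arbitrary $F$, \eqref{eq:coordinates} yields $\grad F(\Phi)=\sum F_i(\Phi)V_i+O_2(\e)$ and
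\[
\operatorname{div}\sum_iF_i(\Phi)V_i=\sum_{i,j}(\delta_{ij}-\Phi_i\Phi_j)F_{ij}(\Phi)-4\sum_i\Phi_iF_i(\Phi)+O_2(\e).
\]
On $S^4$, the operator on the right is the spherical Laplacian. This proves the formula for $\Delta\hat f$, and with it the statement about $\hat1$. For the integral, write $f$ as the sum of a constant and a Laplacian.
\end{proof}

For $z=(\cosh s,a\sinh s)\in\Hyp^5$, where $a\in S^4$, the standard bubble on $S^4$ is
\[
U_z(y)=(\cosh s-\langle a,y\rangle\sinh s)^{-1}.
\]
It satisfies $LU_z=2U_z^3$ and $\|U_z\|_4=1$, and the map $z\mapsto U_z$ pulls $\frac56\|\cdot\|^2$ back to the hyperbolic metric. By Lemma \ref{lem:transplant},
\begin{equation}\label{eq:approx}
N(\hat U_z)=O_H(\e),\qquad\|\hat U_z\|_4^4=1+O(\e),\qquad\tfrac56\|d_z\hat U_z\|^2=g_{\Hyp^5}+O(\e).
\end{equation}
These estimates hold on bounded sets of $z$, together with all derivatives in $z$.

\begin{lemma}\label{lem:six}
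The operator $-\Delta$ has exactly six eigenvalues in $[0,5]$. Five of them are $4+O(\e)$.
\end{lemma}
\begin{proof}
The approximate eigenfunctions $1,\hat y_1,\dots,\hat y_5$ provide six such eigenvalues. To exclude a seventh, it suffices to show that every unit eigenfunction $f$ with eigenvalue $\lambda\le5$ is $o(1)$-close in $L^2$ to the span of $\hat1,\hat y_1,\dots,\hat y_5$. Note that $f=O_\infty(1)$, as in Lemma \ref{lem:smooth}.

Fix $s$, on which the error terms may now depend. Choose constants $c_z=O(1)$ with $\int\hat U_z^4(f-c_z)=0$. Apply Lemma \ref{lem:basic} (3) to $u=\hat U_z$ and $h=u(f-c_z)$. Since $\|h\|^2=\int u^2|df|^2+\int(f-c_z)^2uLu$, we obtain
\[
\int\hat U_z^2|df|^2\ge4\int\hat U_z^4(f-c_z)^2-o(1).
\]
We average over $a\in S^4$. The average of $U_z(y)^4$ is $1$. That of $U_z(y)^2$ is a number $\theta(s)$ which tends to $0$ as $s\to\infty$. Let $\phi(y)$ be the average of $c_zU_z(y)^4$. Jensen's inequality gives $\|f-\hat\phi\|_2^2\le2\theta(s)+o(1)$.

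The eigenvalues of $S^4$ are $0,4,10,\dots$. We may therefore write $\phi=\phi_0+(\Delta+\lambda)\phi_1$, where $\phi_0$ is the orthogonal projection of $\phi$ to the affine functions and $\phi_1$ is bounded in each $C^l$ in terms of $s$. By Lemma \ref{lem:transplant}, $\int f\hat\phi_0=\int f\hat\phi+o(1)$ and $\|\hat\phi_0\|_2\le\|\hat\phi\|_2+o(1)$. Hence $f$ is arbitrarily close to $\hat\phi_0$ if we take first $s$ large and then $\e$ small.
\end{proof}

Up to $O(\e)$, the operator $K_1=L^{-1}$ thus has the eigenvalue $\frac12$ with eigenvector $1$, and the eigenvalue $\frac16$ with eigenvectors $\hat y_i$. Its remaining eigenvalues are at most $\frac17+O(\e)$. Let $\Pi_u$ be the spectral projection of $K_u$ to $(\frac2{13},\infty)$. On a ball of universal radius about $1\in H$, it has rank six and is smooth in $u$, with universal bounds on each derivative. We consider the conformally invariant equations
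\begin{equation}\label{eq:X}
\|u\|_4=1,\qquad N(u)\in\ran\Pi_u.
\end{equation}

\begin{proposition}\label{prop:chart}
There is a universal $r>0$ with the following property. The solutions of \eqref{eq:X} with $\|u-1\|<3r$ form a $5$-manifold, parametrized by $z\mapsto\hat U_z+h(z)$ for $z$ near $(1,0)$, where $h$ and each of its derivatives are $O_H(\e)$. Every $u$ with $\|u-1\|<2r$, $\|u\|_4=1$ and $N(u)=O_H(\e)$ is $O(\e)$-close to this manifold.
\end{proposition}
\begin{proof}
Near $1$, the equations \eqref{eq:X} are equivalent to the vanishing of
\[
\mathcal G(u)=\big(\|u\|_4^4-1,\ (1-\Pi_1)(1-\Pi_u)N(u)\big)\in\R\oplus\ker\Pi_1.
\]
Up to $O(\e)$, the differential at $1$ is $h\mapsto\big(4\int h,(1-\Pi_1)(1-6K_1)h\big)$. Its restriction to $H'=\R1\oplus\ker\Pi_1$ has a universally bounded inverse. The derivatives of $\hat U_z$ at $z=(1,0)$ are the $\hat y_i$, which span an almost orthogonal complement of $H'$. Hence $(z,h)\mapsto\hat U_z+h$, with $h\in H'$, gives coordinates on a ball of universal radius. By \eqref{eq:approx}, $\mathcal G(\hat U_z)$ and its derivatives in $z$ are $O(\e)$. Both assertions now follow from the implicit function theorem.
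\end{proof}

We return to the original metric $g$. Let $X\subset H$ be the set of all solutions of \eqref{eq:X} at distance less than $r$ from some $v_A$. We equip it with the Riemannian metric induced by $\frac56\|\cdot\|^2$. By Proposition \ref{prop:chart} and \eqref{eq:approx}, $X$ is a $5$-manifold with sectional curvature $-1+O(\e)$. Each covariant derivative of its curvature is universally bounded, and so is its second fundamental form. The nearest point projection $p$ to $X$ is therefore well defined and smooth, with bounded differential, at all points which are $O(\e)$-close to some $v_A$. It moves these points by $O(\e)$. Orientation-preserving isometries of $(M,g)$ act isometrically on $X$.

\begin{lemma}\label{lem:positive}
If $u\in X$ is $O(\e)$-close to some $v_A$, then $u$ is smooth and positive, and $u^2g$ is almost round.
\end{lemma}
\begin{proof}
The function $u$ is almost minimal by Lemma \ref{lem:basic}. Write $N(u)=K_uh$, where $h\in\ran\Pi_u$ and $h=O_H(\e)$. Then $Lu=2u^3+u^2h$, and $h$ is a sum of solutions of equations $Lh_j=\lambda_ju^2h_j$. The Brezis--Kato argument puts $u$ and the $h_j$ in every $L^p$, so they are smooth. The negative part $u_-$ is $O_4(\e)$, and
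\[
\|u_-\|^2\le2\|u_-\|_4^4+\|h\|_4\|u_-\|_4^3\le C\e^2\|u_-\|^2.
\]
Thus $u\ge0$, and $u>0$ by the maximum principle. Finally, the $L^2$ norm of $R-12$ for the metric $u^2g$ is $6\|uh\|_2=O(\e)$.
\end{proof}

The implicit function theorem also applies in $C^{2,\alpha}$ at such a point $u$. Near $u$, the manifold $X$ is thus a smooth submanifold of $C^{2,\alpha}(M)$ as well.

\section{A Harnack inequality}\label{sect:harnack}
We have no pointwise control of the Green function of $L$. The logarithmic averages
\[
F_\varphi(u)=\int u^4\log(\varphi/u)
\]
of a supersolution $\varphi$ nevertheless satisfy a gradient estimate, with the same leading constant as on the sphere.

\begin{proposition}\label{prop:harnack}
Let $\varphi\in C^1(M)$ be positive with $L\varphi\ge0$ weakly, and let $u$ be as in Lemma \ref{lem:positive}. Then
\begin{equation}\label{eq:variance}
\int u^4\big(\log(\varphi/u)-F_\varphi(u)\big)^2\le C,
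\end{equation}
and the gradient of $F_\varphi|_X$ at $u$ has length at most $1+C\e$.
\end{proposition}
\begin{proof}
We pass to the almost round metric $u^2g$, so that $u=1$. Put $f=\log\varphi$. For a Lipschitz function $w\ge0$, testing with $w/\varphi$ gives
\begin{equation}\label{eq:log}
\int w|df|^2\le\int\langle dw,df\rangle+\frac16\int Rw.
\end{equation}
The choice $w=1$ yields $\|df\|_2\le C$, and \eqref{eq:variance} follows from \eqref{eq:gap}.

For a unit vector $a\in\R^5$, put $\phi=\sum a_i\Phi_i$, $V=\sum a_iV_i$ and $n=(\phi^2+|V|^2)^{1/2}$. By \eqref{eq:coordinates}, $n=1+O_2(\e)$, $dn=O_2(\e)$ and $\int\phi=O(\e)$. Since $(n-\phi)(n+\phi)=|V|^2$, we have
\[
(n-\phi)|df|^2\ge2df(V)-(n+\phi).
\]
Thus \eqref{eq:log} with $w=n-\phi$ gives $3\int df(V)\le3+C\e$. Integrating by parts, we obtain
\[
4\int\phi\,(f-\bar f)\le1+C\e.
\]
By Proposition \ref{prop:chart}, every unit tangent vector $h$ of $X$ at $1$ equals $\phi+O_2(\e)$ for some $a$. It also satisfies $\int h=0$. Hence $dF_\varphi(h)=4\int h(f-\bar f)\le1+C\e$.
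\end{proof}

\section{Completeness and the instanton moduli space}\label{sect:complete}
Let $M=S^2\times\Sigma_l$ with $l\ge1$, and let $y\in H^2(M;\Z)$ be the pullback of a generator of $H^2(\Sigma_l;\Z)$. In this section we assume that the line bundle with $c_1=y$ has a connection whose curvature has $L^2$ norm at most $\e^2/10$.

For $x\in M$ and $\lambda>0$, let $b_{x,\lambda}$ be the function $\lambda/(\lambda^2+\dist(x,\cdot)^2)$, cut off at a fixed small radius and normalized in $L^4$. Then $N(b_{x,\lambda})\to0$ uniformly as $\lambda\to0$. Choose $\lambda_1$ so that $\|N(b_{x,\lambda})\|\le\e$ for all $x$ and all $\lambda\le\lambda_1$.

\begin{proposition}\label{prop:complete}
There is a connected component $X_0$ of $X$ each of whose points is $O(\e)$-close to some $v_A$. It is complete, and every $b_{x,\lambda}$ with $\lambda\le\lambda_1$ is $O(\e)$-close to it.
\end{proposition}
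\begin{proof}
\textit{Step 1: the moduli space.}
Consider the $SO(3)$-bundle with $w_2=y\bmod2$ and $p_1=-4$. Let $\mathcal M$ be the space of its anti-self-dual connections for a generic metric $g'$ very close to $g$, modulo the full gauge group. Together with the given determinant connection, each of them defines an almost instanton for $g$.

None has holonomy in $O(2)$. Otherwise $T_1,T_2,T_3$ would be pointwise proportional, contrary to Lemma \ref{lem:zero} (2). All stabilizers are therefore trivial. By the generic metrics theorem \cite{FU,DK}, $\mathcal M$ is a manifold of dimension $8-3(1-b_1+b^+)=6l+2$. The moduli space for the determinant one gauge group is a principal $H^1(M;\Z_2)$-covering of $\mathcal M$. This covering defines $2l$ classes in $H^1(\mathcal M;\Z_2)$.

The based flat connections with $w_2=y\bmod2$ form the closed $(6l-3)$-manifold
\[
\mathcal R=\Big\{(\pm a_1,\dots,\pm a_{2l})\in SO(3)^{2l}\ \Big|\ \prod_{i=1}^l[a_{2i-1},a_{2i}]=-1\Big\},
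\]
where the $a_i$ are unit quaternions. None of these connections reduces to $SO(2)$. Its adjoint local system thus has $H^0=H^2=0$ on $\Sigma_l$, and hence also on $M$.

We can therefore use Uhlenbeck compactness and the unobstructed gluing theorem of Taubes and Donaldson (\cite{Do}, \cite[\S\S4.4, 7.2, 8.2]{DK}), which say the following. Outside a compact set, $\mathcal M$ is a fibre bundle over $M\times(0,\lambda_*)$ for some $\lambda_*>0$. The fibre consists of the flat connections together with a gluing parameter, and so is $\mathcal R$. As $\lambda\to0$, a connection over $(x,\lambda)$ converges to the flat connection away from $x$. After rescaling by $1/\lambda$ at $x$, it converges to the standard instanton, with no loss of energy. We denote the bundle projection by $\pi$. For small $\lambda$, we get $w_A^2=b_{\pi(A)}^2+O_2(\e)$. Lemmas \ref{lem:basic} and \ref{lem:zero} then give
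\begin{equation}\label{eq:collar}
v_A=b_{\pi(A)}+O_H(\e).
\end{equation}

\textit{Step 2: a class that detects the fibre.}
On $\mathcal R$, the covering above is induced by $SU(2)^{2l}\to SO(3)^{2l}$. Its classes thus restrict to the generators $x_1,\dots,x_{2l}$ of the ring $H^*(SO(3)^{2l};\Z_2)$. The manifold $\mathcal R$ meets $SO(3)^2\times\{1\}$ transversally. The intersection is the submanifold of $\mathbb{RP}^3\times\mathbb{RP}^3$ defined by $\operatorname{Re}a_1=\operatorname{Re}a_2=\langle a_1,a_2\rangle=0$, whose Poincar\'e dual is $x_1x_2(x_1+x_2)\ne0$. Hence $[\mathcal R]\ne0$ in $H_*(SO(3)^{2l};\Z_2)$. Some monomial $\alpha\in H^{6l-3}(\mathcal M;\Z_2)$ in the covering classes therefore satisfies $\langle\alpha,[\mathcal R]\rangle=1$.

\textit{Step 3: a degree.}
The map $q:\mathcal M\to X$, $q(A)=p(v_A)$, is continuous. It is proper, because $q(A)^2=w_A^2+O_2(\e)$ and $w_A^4$ concentrates at points along every divergent sequence. For $u\in X$, let $[u]\in H^5_c(X;\Z_2)$ be the class of the point, and put
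\[
\deg(u)=\langle q^*[u]\smile\alpha,[\mathcal M]\rangle\in\Z_2.
\]
This number is constant on each component of $X$, and it vanishes outside the image of $q$.

Fix $b_0=b_{x_0,\lambda_0}$ with $\lambda_0$ very small. Let $\mathcal B$ be a closed ball of small universal radius about $(x_0,\lambda_0)$ for the metric $\lambda^{-2}(g+d\lambda^2)$. Let $\varpi$ be the orthogonal projection of $H$ to the tangent space of the family $b$ at $b_0$. After rescaling, $b|_{\mathcal B}$ converges to the standard family on $\R^4$ as $\lambda_0\to0$. It follows that $\varpi\circ b$ is a uniformly bi-Lipschitz chart of $\mathcal B$. It also follows that the tangent vectors of the family at $b_0$ are approximate eigenvectors of $K_{b_0}$ with eigenvalue $\frac16$. By \eqref{eq:collar} and Proposition \ref{prop:chart}, $\varpi$ is then a uniformly bi-Lipschitz chart of $X$ on a ball of universal radius about $b_0$.

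Let $u\in X$ be the point of that ball with $\varpi(u)=\varpi(b_0)$, so that $u=b_0+O_H(\e)$. If $q(A)=u$, then $w_A^2=b_0^2+O_2(\e)$. For small $\lambda_0$, this forces $A$ to lie far out in the end of $\mathcal M$, with $\pi(A)$ in the interior of $\mathcal B$. On $\pi^{-1}(\mathcal B)$, the maps $\varpi\circ q$ and $\varpi\circ b\circ\pi$ differ by $O(\e)$. The linear homotopy between them thus avoids $\varpi(b_0)$ over $\partial\mathcal B$. Consequently $\deg(u)=\langle\alpha,[\mathcal R]\rangle=1$.

The component $X_0$ of $u$ therefore lies in the image of $q$, which is the first assertion. By Proposition \ref{prop:chart}, the closed balls of some fixed radius in $X_0$ are compact, so $X_0$ is complete. For $\lambda\le\lambda_1$, the same proposition shows that $\dist(b_{x,\lambda},X_0)\le r/4$ implies $\dist(b_{x,\lambda},X_0)=O(\e)$. The last assertion follows because $M\times(0,\lambda_1]$ is connected.
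\end{proof}

\section{The upper bound for the Yamabe invariant}\label{sect:upper}
\begin{proof}[Proof of Theorem \ref{thm:action}]
Choose a decreasing sequence of normal subgroups of $\pi_1(M)=\pi_1(\Sigma_k)$, of finite even index and with trivial intersection. Let $M'\to M$ be one of the corresponding Riemannian coverings, with deck group $\Gamma$. Since the degree is even, $M'\cong S^2\times\Sigma_l$ for some $l\ge1$.

We compare Yamabe constants as in Aubin's lemma on coverings \cite{Au}. For $u\in W^{1,2}(M')$, the function $\bar u=(\sum_{\gamma\in\Gamma}\gamma^*u^2)^{1/2}$ on $M$ satisfies
\begin{equation}\label{eq:push}
\|\bar u\|\le\|u\|,\qquad\int_M\bar u^4=\sum_{\gamma\in\Gamma}\int_{M'}u^2\,\gamma^*u^2.
\end{equation}
Hence \eqref{eq:sobolev} holds on $M'$. The class $y$ of $M'$ is $|\Gamma|^{-1}$ times the pullback of that of $M$. It thus has a representative whose $L^2$ norm tends to zero as $|\Gamma|\to\infty$. Therefore Sects.~\ref{sect:prelim}--\ref{sect:complete} apply to $M'$ once $|\Gamma|$ is large. The cutoff radius and the number $\lambda_1$ can be chosen independently of the covering. The group $\Gamma$ permutes the functions $b_{x,\lambda}$, so it preserves $X_0$.

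Let $u\in X_0$. Since $u$ is almost minimal, \eqref{eq:push} and \eqref{eq:sobolev} on $M$ give $\sum_{\gamma\ne1}\int u^2\gamma^*u^2\le C\e^2$. The set
\[
\Omega=\{u>\gamma^*u\text{ for all }\gamma\ne1\}
\]
has disjoint translates, and we conclude that $\int_\Omega u^4\ge1-C\e^2$. Put $f=u^31_\Omega$ and $\varphi=L^{-1}f>0$. By the Cauchy--Schwarz inequality in $H$,
\[
\int f\varphi=\|\varphi\|^2\ge\frac{(\int fu)^2}{\|u\|^2}\ge\frac12-C\e^2.
\]
The function $f_M=\sum_\gamma\gamma^*f$ has norm at most $1$ in $L^{4/3}(M)$. The dual form of \eqref{eq:sobolev} on $M$ gives
\[
\sum_{\gamma\in\Gamma}\int_{M'}f\,\gamma^*\varphi=\int_Mf_ML^{-1}f_M\le\frac12+C\e^2.
\]
Subtracting, we obtain
\begin{equation}\label{eq:mass}
\sum_{\gamma\ne1}\int f\,\gamma^*\varphi\le C\e^2.
\end{equation}

Next we bound each term from below. We have $2\varphi=u+O_H(\e)$, so $\varphi\ge u/4$ on a set that carries half of $\int u^4$. By \eqref{eq:variance}, $F_{\gamma^*\varphi}(\gamma^*u)=F_\varphi(u)\ge-C$. Jensen's inequality on $\Omega$, \eqref{eq:variance} for $\gamma^*\varphi$, and the gradient estimate of Proposition \ref{prop:harnack} now yield
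\[
\int f\,\gamma^*\varphi\ge c\exp F_{\gamma^*\varphi}(u)\ge c\,e^{-(1+C\e)d(u,\gamma^*u)},
\]
where $d$ is the Riemannian distance of $X_0$. Together with \eqref{eq:mass}, this proves
\begin{equation}\label{eq:finite}
\sum_{\gamma\in\Gamma\setminus\{1\}}e^{-(1+C\e)d(u,\gamma^*u)}\le C\e^2\qquad\text{for all }u\in X_0.
\end{equation}

The map $M'\to X_0$, $x\mapsto p(b_{x,\lambda_1})$, is $\Gamma$-equivariant, and its Lipschitz constant is bounded independently of the covering. Lift it to the universal coverings. We obtain an isometric action of $\pi_1(M)$ on $\widetilde X_0$ which covers that of $\Gamma$. Each fixed element moves a base point by an amount bounded independently of $M'$.

The manifolds $\widetilde X_0$ are complete, have infinite injectivity radius, and satisfy uniform bounds on all derivatives of the curvature. Along a subsequence of coverings, they converge smoothly in the pointed sense, together with the actions. The limit $\widetilde X$ is simply connected and has sectional curvature $-1+O(\e)$. Every finite subset of $\pi_1(M)$ eventually injects into $\Gamma$, and $\widetilde X_0\to X_0$ does not increase distances. Hence \eqref{eq:finite} implies \eqref{eq:poincare}.
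\end{proof}

The genus enters through the following lemma.

\begin{lemma}\label{lem:count}
Let $\Hyp^2/\Gamma$ be a closed orientable hyperbolic surface of genus $k$. For $x\in\Hyp^2$ and $1<s\le2$,
\[
\sum_{\gamma\ne1}e^{-sd(x,\gamma x)}\ge\frac{c\,k^{1-2s}}{s-1}.
\]
\end{lemma}
\begin{proof}
Let $D_t$ be the disc of radius $t$ about $x$. The Cauchy--Schwarz inequality on the surface gives
\[
\sum_\gamma|D_t\cap\gamma D_t|=\int_{\Hyp^2/\Gamma}\Big(\sum_\gamma1_{\gamma D_t}\Big)^2\ge\frac{|D_t|^2}{4\pi(k-1)}.
\]
Put $d_\gamma=d(x,\gamma x)$. The set $D_t\cap\gamma D_t$ is empty unless $d_\gamma\le2t$, and it lies in a disc of radius $t-d_\gamma/2+C$. For $t\ge\log k+C$, the term $\gamma=1$ is at most half of the right side. Thus
\[
\sum_{\gamma\ne1,\ d_\gamma\le2t}e^{-d_\gamma/2}\ge\frac{ce^t}k.
\]
Multiply by $e^{-(2s-1)t}$ and integrate over $t\ge\log k+C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
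Let $\e=c_0k^{-1/3}$ with $c_0>0$ small, and suppose that $\mu(M,[g])\ge(1-\e^2)\sigma(S^4)$ for some $g$. Consider the action given by Theorem \ref{thm:action}.

Assume first that $k=1$. By \eqref{eq:poincare}, each nontrivial element of $\Z^2$ moves every point by at least $1$. Since the curvature is at most $-\frac12$, each such element translates a unique axis, and commuting elements have the same axis. This embeds $\Z^2$ as a discrete subgroup of $\R$, which is impossible.

For $k\ge2$, we use the domination theorem of Deroin--Tholozan \cite{DT}. It states that every isometric action of $\pi_1(\Sigma_k)$ on a complete simply connected manifold of sectional curvature at most $-1$ receives an equivariant $1$-Lipschitz map from $\Hyp^2$, for some Fuchsian action on $\Hyp^2$. After rescaling, we obtain an equivariant $(1+C\e)$-Lipschitz map $\Hyp^2\to\widetilde X$. Hence \eqref{eq:poincare} holds for the Fuchsian action, with an exponent $s=1+C_1\e$, where $C_1>0$ is universal. Lemma \ref{lem:count} gives
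\[
C\e^2\ge\frac{c\,k^{-1-2C_1\e}}{\e}.
\]
Since $\e\log k$ is bounded, this means $c_0^3=k\e^3\ge c$. For small $c_0$, this is a contradiction.
\end{proof}

\section{Direct product metrics}\label{sect:lower}
The product $S^2\times\Hyp^2$ is conformal to the complement of a circle in $S^4$, but its compact quotients are scalar flat. We shrink the sphere slightly. This costs $\e^2$ on the universal covering, and passing to a suitable quotient then costs $1/(k\e)$.

\begin{lemma}\label{lem:cover}
On $S^2\times\Hyp^2$ with the metric $g_\e=(1+\e)^{-1}g_{S^2}\oplus g_{\Hyp^2}$, every $u\in C_c^\infty$ satisfies $\int uLu\ge2(1-C\e^2)\|u\|_4^2$.
\end{lemma}
\begin{proof}
In terms of $g_0$, the quotient in question is
\[
(1+\e)^{-1/2}\,\frac{Q_0(u)+\e Q_1(u)}{\|u\|_4^2},\qquad Q_0(u)=\int|du|^2,\quad Q_1(u)=\int|d_1u|^2+\frac{u^2}3.
\]
Here the indices $1,2$ on derivatives refer to the two factors. The spectral gap of $\Hyp^2$ gives $Q_1\le CQ_0$.

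Up to isometries and multiples, the Sobolev extremals for $g_0$ are the functions
\[
U=(\cosh s\cosh t-\sinh s\cos\theta)^{-1},
\]
where $\theta$ and $t$ are distance functions on $S^2$ and $\Hyp^2$. They satisfy $(\Delta_2-\Delta_1)U^{-1}=2U^{-1}$. Multiplying by $U^3$ and integrating, we find $Q_1(U)=Q_0(U)/2$.

Normalize $Q_0(u)=1$, and let $\delta$ be the $Q_0$-distance from $u$ to the extremals. Then $Q_1(u)\ge\frac12-C\delta$. The stability inequality of Bianchi--Egnell \cite{BE}, transported conformally, states that $2\|u\|_4^2\le1-c\delta^2$. The quotient is therefore at least
\[
2(1+\e)^{-1/2}(1+\e/2-C\e\delta)(1+c\delta^2)\ge2(1-C\e^2).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:product}
Let $\Sigma$ be a closed orientable hyperbolic surface of genus $k$, with systole at least $2\ell$ and first positive eigenvalue at least $\nu\in[0,\frac18]$. Assume $0<\e\le c$ and
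\begin{equation}\label{eq:hyp}
\frac1{k\e}+\frac{e^{-\ell}}{\e+\nu}\le\e^2.
\end{equation}
Then $\mu(S^2\times\Sigma,[g_\e])\ge(1-C\e^2)\sigma(S^4)$.
\end{proposition}
\begin{proof}
Distances $d$ and discs will refer to the second factor, and operator norms to $L^{4/3}\to L^4$. The norm of a symmetric kernel is at most the largest $L^2$ norm of its rows, by interpolation.

\textit{Step 1: the Green function.}
Let $\widetilde G$ be the Green function of $L=-\Delta+\e/3$ on the universal covering. Its average over $S^2$ is a multiple of the Green function of $-\Delta+\e/3$ on $\Hyp^2$. The classical Harnack inequality thus gives
\begin{equation}\label{eq:decay}
\widetilde G(x,y)\le Ce^{-(1+c\e)d(x,y)}\qquad\text{for }d(x,y)\ge1.
\end{equation}
The Green function of the quotient is $G(x,y)=\sum_\gamma\widetilde G(x,\gamma y)$. Let $G_t$ be the sum of the terms with $d(x,\gamma y)<t$.

Consider the kernels $A_t(x,y)=e^{-t}\#\{\gamma\mid d(x,\gamma y)<t\}$ on $\Sigma$. Their rows have integral at most $C$, and $A_t\le e^{-t}$ for $t\le\ell$. By the decay of spherical functions, $A_t$ has $L^2$ operator norm at most $Ce^{-\nu t}$ on functions of mean zero. For $t\ge1$ and $t'\ge0$, we also have $A_{t+t'}\le CA_t\circ A_{t'+2}$ pointwise. Indeed, two discs of radii $t$ and $t'+2$ whose centres are less than $t+t'$ apart share a unit disc. Splitting off $A_\ell$ on one side or on both sides, we obtain
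\begin{align*}
A_t\le Ce^{-\ell},\qquad\|A_t(x,\cdot)\|_2&\le Ck^{-1/2}+Ce^{-\ell/2-\nu(t-\ell)}&&(t\ge\ell),\\
A_t&\le Ck^{-1}+Ce^{-\ell-\nu(t-2\ell)}&&(t\ge2\ell).
\end{align*}

By \eqref{eq:decay}, $G-G_\ell\le C\int_\ell^\infty e^{-c\e t}A_t\,dt$. Using \eqref{eq:hyp}, we conclude that
\begin{equation}\label{eq:far}
\|G-G_\ell\|\le\frac C{\e\sqrt k}+\frac{Ce^{-\ell/2}}{\e+\nu}\le C\sqrt\e,\qquad\|G-G_t\|\le Ce^{-t/2}+C\sqrt\e
\end{equation}
for $1\le t\le\ell$. In particular $\|G\|\le C$.

Now let $x,y$ be points of the universal covering with $d=d(x,y)\le3\ell/2$. For $\gamma\ne1$ we have $d(x,\gamma y)\ge2\ell-d$. We split the integral over $t\ge2\ell-d$ at $\ell$ and at $2\ell$, and use $e^{-\ell}\le\e^2$. This gives
\begin{equation}\label{eq:near}
\sum_{\gamma\ne1}\widetilde G(x,\gamma y)\le C\big(e^{d-2\ell}+d\,e^{-\ell}+\e^2\big)\le C\e^2e^{d/3}.
\end{equation}

\textit{Step 2: concentration.}
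Let $u>0$ be a Yamabe minimizer with $\|u\|_4=1$, and put $f=u^3$. Then $u=\lambda Gf$, where $1/\lambda=\|G\|=\int fGf$, and $\lambda\le2$ by Aubin's inequality. We claim that for each $\eta>0$ there is a radius $t_\eta$ such that, for small $\e$, some disc of that radius carries at least $1-\eta$ of the mass $\int u^4$.

This is the concentration-compactness argument of Lions \cite{Li}. By \eqref{eq:far}, $\int fG_{t_0}f\ge\frac14$ for a universal $t_0\ge1$. Cover $\Sigma$ with bounded overlap by discs of radius $2t_0$ centred on a $1$-net, and let $m_i$ be their masses. Then $\int fG_{t_0}f\le C\sum m_i^{3/2}$, so one of the discs has mass at least $c$. Among $n$ consecutive annuli of width $t$ around this disc, one has mass at most $1/n$. Let $m\ge c$ be the mass that this annulus encloses. Splitting $f$ along the annulus and using \eqref{eq:far}, we get
\[
1\le m^{3/2}+(1-m)^{3/2}+C\big(n^{-3/4}+e^{-t/2}+\sqrt\e\big).
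\]
The claim follows by taking $n$ and $t$ large.

\textit{Step 3: the tail.}
Let $d_0$ be the distance from the centre of the disc, and put $W=\min\{e^{d_0/3},\e^{-1/2}\}$. Then $W(x)\le e^{d(x,y)/3}W(y)$, and $e^{d/3}\widetilde G$ is square integrable over $\{d\ge1\}$. Hence $WG_\ell W^{-1}$ has norm at most $C$. Together with \eqref{eq:far}, this yields
\[
\|Wu\|_4\le C\|Wu^3\|_{4/3}+C\le Ce^{t_\eta/3}+C\eta^{1/2}\|Wu\|_4.
\]
Fixing a small universal $\eta$, we obtain $\|Wu\|_4\le C$.

Let $f'$ be the restriction of $f$ to the disc $d_0<\frac32\log(1/\e)$. This radius is at most $3\ell/4$, so the disc lifts to the universal covering. The bound on $Wu$ and H\"older's inequality give
\[
\int(f-f')u\le C\e^2,\qquad\int f'e^{d_0/3}\le C.
\]
We estimate the term $\gamma=1$ of $\int f'Gf'$ by the dual form of Lemma \ref{lem:cover}, and the other terms by \eqref{eq:near}. It follows that
\[
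\frac1\lambda=\int fGf\le\int f'Gf'+\frac2\lambda\int(f-f')u\le\frac12+C\e^2.
\]
Since $\mu(S^2\times\Sigma,[g_\e])=\frac\lambda2\sigma(S^4)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take the principal congruence coverings of a compact arithmetic surface defined by a quaternion algebra over $\mathbb Q$. Buser--Sarnak \cite{BS} showed that their systoles are at least $\frac43\log k-C$. Their first positive eigenvalues are at least $\frac3{16}$, by Selberg's theorem \cite{Se} and the Jacquet--Langlands correspondence \cite{JL}. Thus \eqref{eq:hyp} holds with $\nu=\frac18$ and $\e=Ck^{-1/3}$, and Proposition \ref{prop:product} gives the first assertion.

In every sufficiently large genus there is a hyperbolic surface with systole at least $c\log k$; see Katz--Sabourau \cite{KS}. For it, \eqref{eq:hyp} holds with $\nu=0$ and $\e=Ck^{-c}$. This gives the second assertion, after enlarging $C$ to cover the remaining genera.
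\end{proof}

\begin{remark}
Cai \cite{Ca} has recently constructed surfaces with systole at least $\log k-12\log\log k$ in every large genus. With these, Proposition \ref{prop:product} gives $\sigma(S^4)-\sigma(S^2\times\Sigma_k)\le k^{-1/3+o(1)}$ for all large $k$. It would be interesting to know whether $k^{2/3}\big(\sigma(S^4)-\sigma(S^2\times\Sigma_k)\big)$ converges.
\end{remark}

\end{document}
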